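\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{PROP}{Proposition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Exceptional Minimal Sets]
{Foliations by Curves on Projective Spaces: Existence of Exceptional
Minimal Sets and Prescription of the Limit Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\ge 4$ there is a holomorphic foliation by
curves on $\mathbb P^n$ having a leaf whose closure contains no
singular point. This solves the minimal set problem for polynomial
differential equations in these dimensions. In our example on
$\mathbb P^4$ the minimal set is a real analytic $3$-manifold. We
also realize limit sets of Kleinian groups as transversals of such
minimal sets, and obtain on $\mathbb P^5$ examples which are
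transversely Cantor sets.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{The Minimal Set Problem}
A foliation by curves $\mathcal F$ of degree $d$ on the complex
projective space $\mathbb P^n$ is given by a homogeneous polynomial
vector field of degree $d$ on $\mathbb C^{n+1}$. Its singular set is
the locus where this vector field is radial. It is required to have
codimension at least two, and it is never empty. An {\bf exceptional
minimal set} of $\mathcal F$ is a non-empty compact set
$\mathcal M\subset\mathbb P^n$ such that
\begin{enumerate}
\item $\mathcal M$ contains no singular point of $\mathcal F$;
\item $\mathcal M$ is a union of leaves, each dense in $\mathcal M$;
\item $\mathcal M$ is not a single leaf.
\end{enumerate}
The {\bf minimal set problem} asks whether such sets exist. If they
did not, every solution of a polynomial differential equation would
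accumulate on a singular point, and we would have a complex
counterpart of the Poincar\'e--Bendixson Theorem.

The problem goes back to Camacho, Lins Neto and Sad \cite{CLS}, who
proved that a foliation of $\mathbb P^2$ has at most one exceptional
minimal set. Further constraints were found in \cite{BLM,Cerveau}.
For foliations of {\it codimension} one on $\mathbb P^n$, $n\ge3$,
Lins Neto \cite{LN} showed that all leaves accumulate on the singular
set. Adachi and Brinkschulte \cite{AB} extended this to codimension
one foliations with ample normal bundle on compact manifolds of
dimension at least three. For foliations by curves, Loray and Rebelo
\cite{LR} constructed on every $\mathbb P^n$ open sets of examples
with all leaves dense. We know of no earlier example of an
exceptional minimal set on a projective space of any dimension.

The closest results concern laminations. Ghys \cite{Ghys} and Deroin
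\cite{Deroin} embedded non-trivial compact laminations by Riemann
surfaces in projective spaces, and there are such laminations already
in $\mathbb P^3$, see also \cite{FSW}. The simplest ones lie in flat
$\mathbb P^1$-bundles over curves, and these are tangent to
polynomial vector fields of large degree. The difficulty is to find a
vector field {\it without singularities} on the lamination. Its
degree $d$ cannot be chosen, because $\mathcal O(d-1)$ must restrict
to the cotangent bundle of the leaves. Nor can one clear
denominators, because the lamination meets every hypersurface.

\subsection{An Example in Dimension Four}

\begin{THM}\label{T:main}
For every $n\ge4$ there exists a foliation by curves of degree $17$
on $\mathbb P^n$ with an exceptional minimal set. This set is a
compact real analytic submanifold of dimension three.
\end{THM}

The example can be written down. Put $\eta=x_0y_1-x_1y_0$ and let $v$
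be the following vector field on $\mathbb C^5$:
\begin{equation}\label{E:system}
\left\{
\begin{aligned}
\dot x_0&=\eta^2y_0, \qquad
\dot y_0=\tfrac32\,x_0w-3\eta\,y_0^2y_1,\\
\dot x_1&=\eta^2y_1, \qquad
\dot y_1=-\tfrac32\,x_1w+3\eta\,y_0y_1^2,\\
\dot w&=10\,(x_0^9y_0^3-x_1^9y_1^3)
 -13\,y_0y_1(x_0y_1+x_1y_0)\,w+52\,\eta\,y_0^3y_1^3 .
\end{aligned}\right.
\end{equation}
The foliation of $\mathbb P^4$, with coordinates
$[x_0:x_1:s_0:s_1:s_2]$, is obtained by substituting
\begin{equation}\label{E:subst}
y_0=q_0+s_0^2,\qquad y_1=q_1+s_1^2,\qquad w=q_2+s_2^8,
\end{equation}
where $q_0,q_1,q_2$ are suitably general forms in $x_0,x_1$ of
degrees $2,2,8$.

We do not settle the problem for $n=2$ or $n=3$. Our foliations have
non-isolated singularities, and we do not claim that their minimal
sets persist under perturbation.

\subsection{The Role of the Eccentricity}
The construction comes from an idea of Loray and Pereira \cite{LP}.
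They treat a transversely projective structure as a triple
$(P,\mathcal H,\sigma)$, formed by a $\mathbb P^1$-bundle, a Riccati
foliation and a section. The monodromy can be prescribed, and the
tangencies are controlled by a general position argument. Over a
line they attach to the triple its {\it eccentricity} $-\sigma^2$.
The proof of \cite[Proposition 2]{LP} rests on the observation that
$\sigma$ can avoid a closed invariant set of $\mathcal H$ only when
the eccentricity is positive.

We use this observation constructively, over a curve of higher genus.
We take a triple of positive eccentricity whose section misses a
minimal set $\mathcal M$ of $\mathcal H$. Functions may then have
poles along $\sigma$, and vector fields may vanish there, with no
effect on $\mathcal M$. We look for homogeneous coordinates on
$P\setminus\sigma$ whose derivatives along $\mathcal H$ are
polynomials in these same coordinates. Tangencies of $\sigma$ with
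$\mathcal H$ raise the degree of these derivatives, and this is what
makes the search succeed. The system (\ref{E:system}) comes from a
triple of eccentricity $4$ over a curve of genus $15$.

\subsection{Degree and Number of Minimal Sets}
If the dimension is allowed to grow, quadratic equations suffice.

\begin{PROP}\label{P:degree}
There is a foliation by curves of degree $d$ with an exceptional
minimal set on some projective space if, and only if, $d\ge2$. For
$d\ge17$ there is one on $\mathbb P^n$ for every $n\ge5$.
\end{PROP}

The uniqueness theorem of \cite{CLS} also fails in high dimension.

\begin{PROP}\label{P:many}
For every $n\ge6$ there is a foliation by curves on $\mathbb P^n$
with uncountably many pairwise disjoint exceptional minimal sets.
\end{PROP}

\subsection{The Limit Set}
Let $\Gamma\subset\mathrm{PSL}(2,\mathbb C)$ preserve a closed set
$\Lambda\subset\mathbb P^1$. We say that a minimal set $\mathcal M$
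is {\bf modelled on} $(\Gamma,\Lambda)$ if it lies in a smooth,
locally closed complex surface $S$ with the following properties.
The foliation is regular along $S$ and tangent to it. On $S$ it is
defined by local submersions $h$ to $\mathbb P^1$ which differ by
elements of $\Gamma$, and locally $\mathcal M=h^{-1}(\Lambda)$.

\begin{THM}\label{T:klein}
Let $\Gamma$ be a Kleinian group with limit set $\Lambda$. Suppose
that its domain of discontinuity has an invariant component $U$ on
which $\Gamma$ acts freely, and that $U/\Gamma$ is compact of genus
$g\ge2$. Then for all sufficiently large $n$ there is a foliation by
curves on $\mathbb P^n$ with an exceptional minimal set modelled on
$(\Gamma,\Lambda)$. If $g=2$ this holds for every $n\ge5$.
\end{THM}

Schottky groups of rank two thus give minimal sets in $\mathbb P^5$
which are transversely Cantor sets, and quasi-Fuchsian groups of
genus two give minimal sets which are transversely quasicircles.

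\section{Generalities}

From now on a {\it minimal set} is a non-empty compact set satisfying
conditions (1) and (2) of the introduction. By Zorn's Lemma, every
non-empty compact union of leaves without singular points contains
one.

\subsection{Weighted homogeneous vector fields}
Give positive integer weights to the coordinates
$(x_0,x_1,z_2,\ldots,z_n)$ of $\mathbb C^{n+1}$, with $x_0$ and $x_1$
of weight one and $z_i$ of weight $m_i$. Let $E$ be the generator of
the corresponding $\mathbb C^*$-action. The action is free where
$x=(x_0,x_1)\ne0$, and
\[
W=\{x\neq0\}/\mathbb C^*
\]
is the total space of a vector bundle over $\mathbb P^1$. When all
the weights are one, $W$ is an open subset of $\mathbb P^n$.

A polynomial vector field $v$ has {\bf weight} $k$ if it raises the
weight of homogeneous polynomials by $k$. It then defines a foliation
by curves on $W$. We say that $v$ is {\bf regular} at the points
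where $v\wedge E\ne0$. By a minimal set of $v$ we mean a minimal set
of this foliation along which $v$ is regular.

\begin{lemma}\label{L:max}
A minimal set $\mathcal M\subset W$ of $v$ is not contained in a
fiber of $W\to\mathbb P^1$. If all the weights are one then $v$
defines a foliation of degree $k+1$ on $\mathbb P^n$.
\end{lemma}
\begin{proof}
The set $\mathcal M$ cannot lie in an affine variety, since the
squared norm would be a strictly subharmonic function attaining its
maximum on some leaf. This gives the first assertion. In
$\mathbb P^n$ it shows that $\mathcal M$ meets every hypersurface.
Hence $v\wedge E$ does not vanish on a hypersurface.
\end{proof}

\subsection{Ramified coverings}
Let $S'$ and $S$ be complex surfaces with regular foliations. A
proper surjective holomorphic map $\pi:S'\to S$ will be called a {\bf
leafwise covering} if near each point of $S'$ it has the form
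$(s,h)\mapsto(s^e,h)$, with $e\ge1$, in coordinates where both
foliations are $dh=0$.

\begin{lemma}\label{L:cover}
Let $\pi:S'\to S$ be a leafwise covering and $\mathcal M\subset S$ a
minimal set modelled on $(\Gamma,\Lambda)$. Then every minimal set
$\mathcal M'\subset\pi^{-1}(\mathcal M)$ is modelled on
$(\Gamma,\Lambda)$.
\end{lemma}
\begin{proof}
It is enough to see that $\mathcal M'$ is open in
$\pi^{-1}(\mathcal M)$. Let $\mathcal M^\circ$ be the set of regular
values of $\pi$ in $\mathcal M$. It meets each leaf of $\mathcal M$
in the complement of a discrete set, and this intersection is
connected and dense in $\mathcal M$. For $p\in\mathcal M^\circ$ let
$\nu(p)$ be the cardinality of $\mathcal M'\cap\pi^{-1}(p)$. The
function $\nu$ is constant along the leaves, and it is upper
semicontinuous because $\mathcal M'$ is closed. As all the leaves are
dense, $\nu$ is constant.

A closed subset of a finite covering space whose fibers have constant
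cardinality is open. So every point of $\mathcal M'$ over
$\mathcal M^\circ$ is interior to $\mathcal M'$ in
$\pi^{-1}(\mathcal M)$. The interior is a union of leaves, hence it
is all of $\mathcal M'$.
\end{proof}

\subsection{Extraction of roots}
The weights can be removed one at a time.

\begin{prop}\label{P:roots}
Let $v$ be a polynomial vector field of weight $k$ on
$\mathbb C^{n+1}$ with a minimal set $\mathcal M\subset W$ modelled
on $(\Gamma,\Lambda)$, where $\Lambda$ has empty interior. Then there
is a foliation of degree $k+1+\sum_i(m_i-1)$ on $\mathbb P^n$ with a
minimal set modelled on $(\Gamma,\Lambda)$ and contained in
$\{x\ne0\}$.
\end{prop}
\begin{proof}
Let $S\supset\mathcal M$ be the surface in the definition. We may
assume that each of its components meets $\mathcal M$. Let $z$ be a
coordinate of weight $m>1$ and let $Q\simeq\mathbb C^{m+1}$ be the
space of forms of degree $m$ in $x_0,x_1$. We first find $q\in Q$
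such that the equations
\begin{equation}\label{E:bad}
q(x)=z,\qquad dq_x(v(x))=v(z)
\end{equation}
have no common solution on $\mathcal M$.

Let $C\subset S$ be the zero set of $x_0v(x_1)-x_1v(x_0)$. It
contains no open piece of a leaf of $\mathcal M$. Otherwise that
leaf, and therefore $\mathcal M$, would lie in a fiber of
$W\to\mathbb P^1$, against Lemma \ref{L:max}. In particular $C$ is a
curve, possibly empty. Moreover $\mathcal M$ contains no open piece
of $C$. Such a piece would be somewhere transverse to the leaves, and
$\Lambda$ would have interior points.

At a point of $S\setminus C$ the vectors $x$ and $v(x)$ form a basis
of $\mathbb C^2$. Since $dq_x(x)=mq(x)$, the equations (\ref{E:bad})
are two independent affine conditions on $q$. Their solutions thus
form a manifold $I_1\subset(S\setminus C)\times Q$ of dimension
$m+1$. The solutions of the first equation alone over the smooth part
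of $C$ form a manifold $I_2$, also of dimension $m+1$. In both
manifolds the points over $\mathcal M$ form a closed set with empty
interior. The images of these two sets in $Q$ are meager: the
critical values of $I_j\to Q$ form a $\sigma$-compact set of measure
zero, and away from the critical points the projection is a local
biholomorphism. Finally, each of the countably many singular points
of $C$ excludes a hyperplane of $Q$. Baire's Theorem gives the
required $q$.

Put $f=z-q(x)$. After shrinking $S$ around $\mathcal M$, we have
$v(f)\neq0$ at all points of $S\cap\{f=0\}$. Replace $z$ by a
coordinate $s$ of weight one through $z=q(x)+s^m$. This defines a
finite map $\pi:W'\to W$. Define $v'$ by
\[
v'(s)=v(f),\qquad v'(\xi)=ms^{m-1}v(\xi)
\quad\text{for every other coordinate }\xi .
\]
Then $v'=ms^{m-1}\pi^*v$ is polynomial of weight $k+m-1$. It is
regular along $S'=\pi^{-1}(S)$. This is clear for $s\ne0$, while for
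$s=0$ we have $v'(s)\ne0$ and the Euler field is non-zero and tangent
to $\{s=0\}$.

Near a point of $S\cap\{f=0\}$, in a chart $x_0=1$ or $x_1=1$, the
function $f$ and a local first integral $h$ are coordinates on $S$.
Hence $S'$ is smooth with coordinates $(s,h)$, and $\pi:S'\to S$ is a
leafwise covering. By Lemma \ref{L:cover}, $v'$ has a minimal set
modelled on $(\Gamma,\Lambda)$. We repeat the operation until all the
weights are one, and apply Lemma \ref{L:max}.
\end{proof}

\begin{remark}\label{R:up}\rm
Any example on $\mathbb P^n$ gives one of the same degree on
$\mathbb P^{n+1}$. It suffices to add a coordinate $z$ with $v(z)=0$
and to keep the minimal sets in $\{z=0\}$.
\end{remark}

\section{Existence of Exceptional Minimal Sets}

In this section $v$ is the vector field (\ref{E:system}). We give
$x_0,x_1,y_0,y_1,w$ the weights $1,1,2,2,8$. Then $\eta$ has weight
$3$ and $v$ has weight $7$. The involution
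\[
\iota(x_0,x_1,y_0,y_1,w)=(x_1,x_0,y_1,y_0,-w)
\]
changes the sign of $\eta$ and preserves $v$.

\subsection{An invariant surface}
Write $X=x_0y_1$, $Y=x_1y_0$ and $p=y_0y_1$, so that $\eta=X-Y$.
Consider the polynomials of weight $10$
\begin{align*}
F_0&=x_0^2w-\eta\,y_0^2(3X-Y)+x_1^{10},\\
F_1&=x_1^2w+\eta\,y_1^2(X-3Y)-x_0^{10}.
\end{align*}
They satisfy $\iota^*F_0=-F_1$ and
\begin{equation}\label{E:curve}
x_0^2F_1-x_1^2F_0=\eta^4-x_0^{12}-x_1^{12}.
\end{equation}

\begin{lemma}\label{L:invariant}
The ideal $(F_0,F_1)$ is invariant by $v$.
\end{lemma}
\begin{proof}
From (\ref{E:system}) we get
\[
v(X)=\eta^2p-\tfrac32x_0x_1w+3\eta pX,\qquad
v(Y)=\eta^2p+\tfrac32x_0x_1w-3\eta pY,
\]
and then
\begin{align*}
v\big(\eta y_0^2(3X-Y)\big)
 &=x_0y_0w\,(9X^2-27XY+12Y^2)\\
 &\quad+\eta py_0^2\,(2X^2+20XY-10Y^2),\\
v\big(x_0^2w+x_1^{10}\big)
 &=x_0y_0w\,(-11X^2-17XY+2Y^2)+52\,\eta py_0^2X^2\\
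 &\quad+10\,x_0^{11}y_0^3+10\,x_1^{10}p\,(Y-2X).
\end{align*}
Subtracting,
\begin{align*}
\tfrac1{10}v(F_0)
 &=-x_0y_0w\,(2X^2-XY+Y^2)+\eta py_0^2\,(5X^2-2XY+Y^2)\\
 &\quad+x_0^{11}y_0^3+x_1^{10}p\,(Y-2X)\\
 &=p\,(Y-2X)\,F_0-x_0y_0^3\,F_1 .
\end{align*}
Applying $\iota$ we find that $v(F_1)\in(F_0,F_1)$ as well.
\end{proof}

Let $S=\{F_0=F_1=0\}\subset W$. By (\ref{E:curve}), the functions
$x_0,x_1,\eta$ map $S$ to the smooth compact curve
\[
B=\{\eta^4=x_0^{12}+x_1^{12}\}\subset\mathbb P(1,1,3).
\]
In the chart $x_0=1$ put $t=x_1$ and $u=y_0$. Then $y_1=\eta+tu$, the
equation $F_0=0$ reads
\begin{equation}\label{E:w}
w=\eta u^2(2y_1+\eta)-t^{10},
\end{equation}
and $F_1=0$ becomes $\eta^4=1+t^{12}$. So in this chart $S$ is the
product of the affine part of $B$ with the $u$-line. The chart
$x_1=1$ is obtained by applying $\iota$, and its fiber coordinate is
$(\eta+tu)/t^2$. Therefore $S$ is a bundle of affine lines over $B$.
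Adding a point to each fiber we obtain a $\mathbb P^1$-bundle
$P\to B$ and a section $\sigma$ with $S=P\setminus\sigma$.

\subsection{The Riccati foliation}
In the chart $x_0=1$ the foliation is generated by $v-\eta^2uE$.
Using (\ref{E:w}), we find that its restriction to $S$ is
\begin{equation}\label{E:riccati}
\eta^3\frac{\partial}{\partial t}+3t^{11}\frac{\partial}{\partial\eta}
-\frac12\left(\eta^2u^2+3t^{10}\right)\frac{\partial}{\partial u}.
\end{equation}
The first two terms form a vector field without zeros on
$\{\eta^4=1+t^{12}\}$, and the last one is quadratic in $u$. The same
holds in the other chart. Thus $v$ is regular along $S$, and it
induces a foliation $\mathcal H$ of $P$ transverse to {\it every}
fiber.

Let $\widetilde B$ be the universal covering of $B$. On the pull-back
of $P$ to $\widetilde B$ the foliation has a first integral $h$, with
values in $\mathbb P^1$, which is an isomorphism on each fiber. It is
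unique up to a M\"obius transformation, and it is equivariant for the
monodromy $\rho:\pi_1(B)\to\mathrm{PSL}(2,\mathbb C)$. We set
\[
\Gamma=\rho(\pi_1(B)),\qquad
\tau=h\circ\sigma:\widetilde B\to\mathbb P^1 .
\]

\subsection{The monodromy}
Let $\mathbb D$ be the unit disc. We write $\{\varphi,t\}$ for the
Schwarzian derivative of $\varphi$ with respect to $t$.

\begin{lemma}\label{L:disc}
For a suitable choice of $h$, the group $\Gamma$ preserves
$\mathbb D$ and $\tau$ is a non-constant map to $\mathbb D$.
\end{lemma}
\begin{proof}
Since $3\pi/4<5\pi/6$, the Poincar\'e disc contains a regular
dodecagon centered at $0$ with angles $3\pi/4$. Let $\varphi$ map the
disc $|t|<1$ conformally onto it, with $\varphi(0)=0$. This map
commutes with the rotation of order $12$, so we may assume that the
vertices correspond to the roots of $f=1+t^{12}$.

We use Schwarz's theory of circular polygons, see \cite[Chapter
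V]{Nehari}. By reflection, $\varphi$ continues along every path in
$\mathbb P^1$ avoiding these roots. All its branches take values in
$\mathbb D$, and they differ by automorphisms of $\mathbb D$. The
quadratic differential $\{\varphi,t\}dt^2$ is rational. Its only
poles are the roots of $f$, and they are double with leading
coefficient $\frac12(1-(3/4)^2)=\frac7{32}$. Hence
$\{\varphi,t\}=N/f^2$ with $N$ a polynomial of degree at most $20$.
Invariance under the rotation forces $N=ct^{10}$. The leading
coefficient at a root of $f$ is then $-c/144$, and so
\[
\{\varphi,t\}=-\frac{63}{2}\,\frac{t^{10}}{f^2}.
\]

Near the point $(t,\eta)=(0,1)$ of $B$ take a coordinate $\psi$ with
$d\psi=dt/\eta=f^{-1/4}dt$. We have
\[
\{\psi,t\}=-33\,\frac{t^{10}}{f}+\frac{63}2\,\frac{t^{22}}{f^2},
\qquad
\{\varphi,\psi\}=\eta^2\big(\{\varphi,t\}-\{\psi,t\}\big)
=\frac{3t^{10}}{2\eta^2}.
\]
Denote $d/d\psi$ by a prime. By (\ref{E:riccati}), the leaves are the
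solutions of $u'=-\frac12u^2-\{\varphi,\psi\}$. The function
$r=\varphi''/\varphi'$ satisfies $r'=\frac12r^2+\{\varphi,\psi\}$.
Along the leaves we thus have $(u+r)'=\frac12(r^2-u^2)$, and it
follows that
\[
h=\varphi-\frac{2\varphi'}{u+r}
\]
is a first integral. It is a M\"obius function of $u$ equal to
$\varphi$ at $u=\infty$.

With this choice, $\tau$ is the analytic continuation of $\varphi$.
Hence $\Gamma$ preserves $\mathbb D$, and $|\tau|<1$ outside a
discrete subset of $\widetilde B$. By the maximum principle
$|\tau|<1$ everywhere.
\end{proof}

\begin{lemma}\label{L:minimal}
Every orbit of $\Gamma$ in $\partial\mathbb D$ is dense in
$\partial\mathbb D$.
\end{lemma}
\begin{proof}
Since $B$ is compact, the open set $\tau(\widetilde B)$ is equal to
$\Gamma K$ for some compact $K\subset\mathbb D$. It therefore
contains a hyperbolic ball of fixed radius around each of its points.
So $\Gamma K=\mathbb D$.

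Let $\Lambda$ be a closed, invariant, non-empty proper subset of
$\partial\mathbb D$. Take $\gamma_j\in\Gamma$ and $k_j\in K$ with
$\gamma_jk_j$ converging to a point of
$\partial\mathbb D\setminus\Lambda$. The visual diameter of $\Lambda$
seen from $\gamma_jk_j$ tends to zero. It is equal to the visual
diameter seen from $k_j$, so $\Lambda$ is a single point.

Pass to the upper half-plane, with this point at infinity. The smooth
$1$-form $d(\operatorname{Re}\tau)/\operatorname{Im}\tau$ then
descends to $B$. Its differential is the pull-back by $\tau$ of the
hyperbolic area form, which has positive integral over $B$. This
contradicts Stokes' Theorem.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
By Lemma \ref{L:disc}, the condition $|h|=1$ defines a circle bundle
$\mathcal M\subset P$ over $B$ which is disjoint from $\sigma$. It is
therefore a compact subset of $S\subset W$, and $v$ is regular along
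it. By Lemma \ref{L:minimal} it is a minimal set, modelled on
$(\Gamma,\partial\mathbb D)$.

Proposition \ref{P:roots}, which here amounts to the substitution
(\ref{E:subst}), gives a foliation of degree $8+1+1+7=17$ on
$\mathbb P^4$ with a minimal set modelled on
$(\Gamma,\partial\mathbb D)$. Such a set is a real analytic
$3$-manifold, and in particular it is not a leaf. For $n>4$ use
Remark \ref{R:up}. \qed

\begin{remark}\rm
The curve $B$ has genus $15$. By (\ref{E:riccati}) the tangency
divisor of $\sigma$ and $\mathcal H$ is $\{\eta^2=0\}$, of degree
$24$. The count of tangencies used in \cite[Proposition 1]{LP} gives
the eccentricity $-\sigma^2=28-24=4$. As a hypersurface of $P$, the
set $\mathcal M$ is the boundary of a flat disc bundle, of the kind
studied by Diederich and Ohsawa \cite{DO}.
\end{remark}

\section{Degree and Number of Minimal Sets}

Let $\tilde v$ be the homogeneous vector field of degree $17$ on
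$\mathbb C^5$ just constructed. Its minimal set is contained in
$\{x\ne0\}$.

\subsection{Changing the degree: Proof of Proposition \ref{P:degree}}
Let $d\ge17$. Add a coordinate $z$ of weight $d-16$ and set
$\tilde v(z)=0$. The resulting vector field has weight $16$ and has a
minimal set in $\{z=0\}$. Proposition \ref{P:roots} gives an example
of degree $d$ on $\mathbb P^5$, and Remark \ref{R:up} gives one on
$\mathbb P^n$ for $n>5$.

Now let $d\ge2$. Take an example $v$ of degree $16(d-1)+1$ on
$\mathbb P^5$. If $\mu$ is a monomial of degree $16$ then $v(\mu)$
has degree $16d$, so it is a form of degree $d$ in the monomials of
degree $16$. These forms define a homogeneous vector field of degree
$d$ on the target of the Veronese embedding of degree $16$. It
restricts to $v$ on the image, so it is regular along the image of
the minimal set. As in Lemma \ref{L:max}, the foliation it defines
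has degree $d$.

Conversely, the leaves of a foliation of degree $0$ are lines through
the singular point. In degree $1$ they are the curves
$T\mapsto[e^{TA}z]$ for some matrix $A$. Let $T$ go to infinity along
a ray on which distinct eigenvalues $\lambda$ give distinct values of
$\operatorname{Re}(T\lambda)$. Then $[e^{TA}z]$ converges to the
class of an eigenvector, which is a singular point. \qed

\subsection{Proof of Proposition \ref{P:many}}
By construction $\tilde v(x_i)=J\eta^2y_i$, where $J=32s_0s_1s_2^7$
and $y_0,y_1$ are the quadratic forms (\ref{E:subst}). Add two
coordinates $\xi_0,\xi_1$ and set
\[
\tilde v(\xi_i)=J\,\eta\,(\xi_0y_1-\xi_1y_0)\,y_i ,\qquad i=0,1 .
\]
This is a homogeneous vector field of degree $17$ on $\mathbb C^7$.
For each $c\in\mathbb C$ the subspace $\{\xi=cx\}$ is invariant and
carries a copy of the original vector field, hence an exceptional
minimal set. Two of these subspaces meet only inside $\{x=0\}$, so
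the minimal sets are pairwise disjoint. For $n>6$ use Remark
\ref{R:up}. \qed

\section{The Limit Set}

For a general Kleinian group we have no formula like
(\ref{E:system}). The natural coordinates are automorphic forms and
their derivatives, but differentiation keeps producing new functions.
Indeed the ring of quasimodular forms of a cocompact Fuchsian group
is never finitely generated \cite{OA}. We get around this by a double
covering, which creates tangencies between the section and the
foliation.

\subsection{Rings stable under a derivation}

\begin{lemma}\label{L:close}
Let $R$ be an algebra of holomorphic functions on a manifold
$\Omega$, $\mathfrak n$ an ideal of $R$, and $D$ a holomorphic vector
field. Suppose that for some holomorphic functions
$\zeta_1,\ldots,\zeta_\ell$ and some $N\ge1$ we have
\[
DR\subset R+\sum_iR\,\zeta_i
\qquad\text{and}\qquad \mathfrak n^N\zeta_i\subset R .
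\]
If $G\in\mathfrak n^{2N+1}$ and $z^2=G$, then the algebra
$R'=R[z,z\zeta_1,\ldots,z\zeta_\ell]$ is stable under $D'=2zD$.
\end{lemma}
\begin{proof}
Clearly $D'R\subset R'$. Since $\mathfrak n^N DR\subset R$, the
function $D'z=DG$ belongs to $\mathfrak n^N$. It remains to consider
\[
D'(z\zeta_i)=\zeta_i\,DG+2G\,D\zeta_i .
\]
The first term is in $R$. For the second, write $G$ as a sum of
products $\mu\mu'$ with $\mu\in\mathfrak n^N$ and
$\mu'\in\mathfrak n^{N+1}$, and note that
\[
\mu\mu'D\zeta_i=\mu'D(\mu\zeta_i)-(\mu'\zeta_i)\,D\mu .
\]
Here $\mu\zeta_i\in R$, $\mu'\zeta_i\in\mathfrak n$ and
$D\mu\in\mathfrak n^{N-1}DR$. So both terms lie in
$\mathfrak n^NDR\subset R$.
\end{proof}

\subsection{Homogeneous coordinates on the flat bundle}\label{S:frames}
Let $\Gamma$, $U$ and $\Lambda$ be as in Theorem \ref{T:klein}, and
put $B=U/\Gamma$. Since $g\ge2$ the group $\Gamma$ is non-elementary.
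Thus $\Lambda$ is perfect and nowhere dense, and all the orbits in
$\Lambda$ are dense in it, see \cite{Maskit}. We may assume that
$\infty\in\Lambda$. Set
\[
\Omega_0=\Gamma\backslash
\{\gamma\in\mathrm{PSL}(2,\mathbb C)\,:\,\gamma(0)\in U\}.
\]
Composition on the right with $T\mapsto\lambda T$ defines a
$\mathbb C^*$-action on $\Omega_0$, with generator $E$. Composition
on the right with translations defines a vector field $D_0$ of weight
one, everywhere independent of $E$. Both vector fields annihilate
$h=\gamma(\infty)$. With $\tau=\gamma(0)$ we have
\[
S_0=\Omega_0/\mathbb C^*
=\{(\tau,h)\in U\times\mathbb P^1:\tau\ne h\}/\Gamma .
\]
This is the flat $\mathbb P^1$-bundle over $B$ with its diagonal
section removed, and $D_0$ induces on it the foliation $dh=0$. Since
$U\cap\Lambda=\emptyset$, the compact set $(U\times\Lambda)/\Gamma$
lies in $S_0$. It is a minimal set modelled on $(\Gamma,\Lambda)$.

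The numbers $\gamma(0),\gamma'(0),\gamma''(0)$ are local coordinates
on $\Omega_0$. They exhibit it as a bundle of affine lines over the
space $T^\times B$ of non-zero tangent vectors of $B$. We regard the
canonical ring $C=\bigoplus_j\mathrm H^0(B,K_B^{\otimes j})$ as a
ring of functions on $\Omega_0$: the differential $\phi(\tau)d\tau^j$
is the function $\phi(\gamma(0))\gamma'(0)^j$, of weight $j$. The
homogeneous elements of $C$ are exactly the homogeneous holomorphic
functions which do not depend on $\gamma''(0)$. As $K_B$ is ample,
$C$ is finitely generated and its generators embed $T^\times B$ in an
affine space.

Choose $a,b\in\mathrm H^0(B,K_B)$ with simple zeros and no common
zero. Put $y_0=D_0a$, $y_1=D_0b$ and $R_0=C[y_0,y_1]$. If
$a=\phi\,d\tau$ then
\[
y_0=\phi'(\tau)\gamma'(0)^2+\phi(\tau)\gamma''(0).
\]
So $y_0$ is an affine coordinate on the fibers of
$\Omega_0\to T^\times B$ where $a\ne0$, and likewise $y_1$ where
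$b\neq0$. Therefore the generators of $R_0$ embed $\Omega_0$.

\begin{lemma}\label{L:brackets}
The functions $aD_0y_0$ and $bD_0y_1$ belong to $R_0$. Moreover
$(a,b)^2D_0R_0\subset R_0$.
\end{lemma}
\begin{proof}
We use the first two Rankin--Cohen brackets, cf. \cite{Zagier}. Let
$l=\phi\,d\tau$ be a linear combination of $a$ and $b$. If $c\in C$
has weight $j$, then $lD_0c-jcD_0l$ does not depend on $\gamma''(0)$
and so belongs to $C$. Thus $(a,b)D_0C\subset R_0$. Since $\gamma$
has zero Schwarzian derivative,
\[
lD_0^2l-\tfrac32(D_0l)^2
=\left(\phi\phi''-\tfrac32\phi'^2\right)\gamma'(0)^4\in C .
\]
Taking $l=a$, $b$ and $a+b$, we see that $aD_0y_0$, $bD_0y_1$ and
$aD_0y_1+bD_0y_0$ are in $R_0$. Multiplying the last one by $a$ and
by $b$ shows that $a^2D_0y_1$ and $b^2D_0y_0$ are in $R_0$ too.
\end{proof}

\subsection{Prescribing the limit set: Proof of Theorem \ref{T:klein}}
We first treat arbitrary genus, and then reduce the number of
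coordinates in genus two.

\medskip

\noindent{\bf Construction of the vector field.}
Take $\Omega=\Omega_0$, $R=R_0$, $D=D_0$, $(x_0,x_1)=(a,b)$ and
$\mathfrak n=(x_0,x_1)$. Fix finitely many homogeneous generators of
$R$, among them $x_0$ and $x_1$, and let the $\zeta_i$ be their
derivatives. By Lemma \ref{L:brackets}, the hypotheses of Lemma
\ref{L:close} hold with $N=2$.

Let $G$ be a general form of degree $10$ in $x_0,x_1$. Its zeros on
$B$ are simple and the foliation is transverse to the fibers, so
$DG\ne0$ on $\{G=0\}$. Hence
\[
\Omega'=\{z^2=G\}\subset\Omega\times\mathbb C,
\]
with $z$ of weight $5$, is smooth. The vector field $D'=2zD$ is
holomorphic on $\Omega'$. It is everywhere independent of $E$,
because on $\{z=0\}$ we have $D'z=DG\neq0$ and $Ez=0$. The map
$\Omega'/\mathbb C^*\to\Omega/\mathbb C^*$ is a leafwise covering. By
Lemma \ref{L:cover}, the surface $\Omega'/\mathbb C^*$ contains a
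minimal set modelled on $(\Gamma,\Lambda)$.

The generators of $R$, together with $z$ and the $z\zeta_i$, embed
$\Omega'$ equivariantly in the subset $\{x\ne0\}$ of some
$\mathbb C^{n+1}$. By Lemma \ref{L:close}, the derivative under $D'$
of each coordinate is a polynomial in the coordinates. We can take
these polynomials weighted homogeneous. They are the components of a
weighted homogeneous vector field on $\mathbb C^{n+1}$ which
restricts to $D'$ on $\Omega'$. Proposition \ref{P:roots} now gives a
foliation of $\mathbb P^n$ with a minimal set modelled on
$(\Gamma,\Lambda)$. It is exceptional since $\Lambda$ is uncountable.

\medskip

\noindent{\bf The case of genus two.}
Write $B$ as $\theta^2=f(t)$, with $a=dt/\theta$ and $b=ta$. The ring
$C$ is generated by $a$, $b$ and $\theta a^3$, and
\[
\theta a^3=a^2D_0t=ay_1-by_0 .
\]
Hence $R_0=\mathbb C[a,b,y_0,y_1]$.

Double all the weights, and let $\Omega$ be the covering of
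$\Omega_0$ given by $x_0^2=a$ and $x_1^2=b$, with $x_0,x_1$ of weight
one. It is smooth, and it is embedded by the four generators of
$R=\mathbb C[x_0,x_1,y_0,y_1]$. Its quotient by $\mathbb C^*$ is the
pull-back of $S_0$ to the double covering of $B$ ramified over
$\{ab=0\}$, so it is a leafwise covering of $S_0$. Put
\[
D=2x_0x_1D_0,\qquad \zeta=x_0D_0y_0+x_1D_0y_1 .
\]
Then
\begin{align*}
Dx_0&=x_1y_0, & Dy_0&=2(x_1\zeta-bD_0y_1),\\
Dx_1&=x_0y_1, & Dy_1&=2(x_0\zeta-aD_0y_0).
\end{align*}
Since the zeros of $a$ and $b$ are simple and distinct, $Dx_i\ne0$ on
$\{x_i=0\}$. So $D$ is holomorphic and everywhere independent of $E$.

By Lemma \ref{L:brackets} we have $DR\subset R+R\zeta$. Every
monomial of degree five in $x_0,x_1$ is divisible by $a^2$, $ab$ or
$b^2$. The same lemma thus gives $\mathfrak n^4\zeta\subset R$ for
$\mathfrak n=(x_0,x_1)$. The hypotheses of Lemma \ref{L:close} now
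hold with $N=4$ and a single function $\zeta$. A form of degree $10$
lies in $\mathfrak n^9$, so the construction above applies unchanged.
It uses only the six coordinates $x_0,x_1,y_0,y_1,z,z\zeta$, and
gives a foliation of $\mathbb P^5$.

In both cases Remark \ref{R:up} provides the examples in all larger
dimensions. \qed

\end{document}
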